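\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\begin{document}

\title{One-dimensional symmetry of flat minimizers of the Allen--Cahn energy in Carnot groups\thanks{\textbf{2020 AMS Classification}: Primary 35H20. Secondary: 35J61, 35B08, 35B65. \textbf{Keywords}: Carnot groups, De Giorgi's conjecture, improvement of flatness.}}
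\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the horizontal gradient on a Carnot group $\G$ of any step. We consider local minimizers of
\[
\int\tfrac12|Xu|^2+\tfrac12(1-u^2)^2\,dx
\]
and we determine when Savin's flatness theorem holds. Entire minimizers which are sufficiently close, at large scales, to a vertical half-space with normal $\nu$ are all one-dimensional if and only if $[\nu^\perp,\nu^\perp]$ is the whole second layer. In particular the theorem is true in the Heisenberg groups $\HH^k$, $k\ge2$, and false in $\HH^1$. The positive part follows from an interior $C^{1,\alpha}$ estimate for the zero set which does not depend on the thickness of the transition layer.
\end{abstract}

\section{Introduction}

Let $X_1,\dots,X_q$ be an orthonormal basis of the first layer of a Carnot group $\G=(\R^n,\circ)$, $q<n$, and let $\Delta=\sum_iX_i^2$. The Allen--Cahn equation
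\begin{equation}\label{AC}
\Delta u=W'(u),\qquad W(u)=\tfrac12(1-u^2)^2,
\end{equation}
is the Euler--Lagrange equation of
\[
J(u;\Omega)=\int_\Omega\tfrac12|Xu|^2+W(u)\,dx .
\]
For the Euclidean Laplacian, De Giorgi conjectured that bounded monotone entire solutions are one-dimensional when $n\le8$. This was proved in \cite{GG}, \cite{AmC} for $n=2,3$, and by Savin \cite{S} for $n\le8$ when the solution has limits $\pm1$ in the direction of monotonicity. The core of \cite{S} is a \emph{flatness theorem}, valid in every dimension: an entire minimizer whose zero set is flat enough at arbitrarily large scales is one-dimensional. Another proof, with uniform $C^{1,\alpha}$ estimates for the level sets, is due to Wang \cite{W}.

The same symmetry problem has been studied in Carnot groups for twenty-five years. Birindelli--Prajapat \cite{BP} and Birindelli--Lanconelli \cite{BL1} proved one-dimensional symmetry when $u\to\pm1$ \emph{uniformly} with respect to a horizontal coordinate, an assumption which confines the zero set to a slab of finite width. On the other hand, every Heisenberg group carries solutions which increase from $-1$ to $1$ along the center and are not one-dimensional \cite{BL2}; see \cite{BV2} for the Grushin plane. Such solutions are minimizers, so some flatness must be assumed whatever the dimension. For the Heisenberg group we can also quote the density estimates of Birindelli--Valdinoci \cite{BV1} and the geometric inequality of Ferrari--Valdinoci \cite{FV}. As far as we know, the validity of the flatness theorem has not been decided in any noncommutative Carnot group.

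In this paper we decide it in all of them. Briefly (see \S\ref{sec:results} for precise statements), flatness in the horizontal direction $\nu$ forces one-dimensional symmetry exactly when the vertical hyperplane orthogonal to $\nu$ is itself a Carnot group. This is the case for every $\nu$ if and only if $\HH^1$ is not a quotient of $\G$.

One step of the proof resembles the approximation which Zhu, Bramanti and Niu \cite{ZBN} used for $HW^{1,p}$ estimates, after Caffarelli--Peral \cite{CP} and Byun--Wang \cite{BW}. By compactness, a solution is approximated by a solution of an equation with constant coefficients on a Carnot group. The interior bounds for the latter are transferred back, and the dilations make it possible to repeat this step at every scale. Here the function to be approximated is the height of the transition layer, and the group is the vertical hyperplane.

The main difficulty is to obtain compactness. Savin derives it from a measure estimate of Alexandrov--Bakelman--Pucci type, and Wang from the monotonicity formula and Allard's method. We use neither. We write $u=\tanh(t+V)$, where $t$ is the coordinate along $\nu$. Up to a null Lagrangian, $J$ becomes a weighted Dirichlet integral of $V$. The weight depends on $V$, but on each level set of $V$ it is an explicit function of $t$, and this suffices for an iteration on the level sets. Several ingredients have earlier sources. The function $\tanh^{-1}u$ is used in \cite{W}. The iteration is De Giorgi's, in the form of \cite{LU} where only a supremum appears on the right of the energy inequality. The passage from oscillation decay to improvement of flatness follows \cite{S}. The isoperimetry of vertical hyperplanes was exploited by Monti--Vittone \cite{MV} for minimizers of the perimeter in $\HH^k$, $k\ge2$; see also \cite{MS}, \cite{PSV}. Our counterexamples are modelled on the minimizing cones of Monti--Serra Cassano--Vittone \cite{MSV}.

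The plan is the following. Section 2 contains the preliminaries and the statements. In Section 3 we prove that the height of a flat layer decays. In Section 4 we approximate the height by a harmonic function on the vertical hyperplane. Section 5 completes the proof of the local estimate, and Section 6 contains the counterexamples.

\section{Preliminaries and statement of the results}

\subsection{Background on Carnot groups}

We refer to \cite{BLU}, \cite{F} for the following facts. We identify $\G$ with its Lie algebra $\fg=\fg_1\oplus\dots\oplus\fg_s$ through the exponential map, and we write $xy$ for $x\circ y$. The dilations are $\delta_r$ and the homogeneous dimension is $Q$. We regard $Xu=(X_1u,\dots,X_qu)$ as a vector of $\fg_1$ and set $X_\nu u=\langle Xu,\nu\rangle$. Let $d$ be the Carnot--Carath\'eodory distance defined by the scalar product of $\fg_1$, and $\|x\|=d(0,x)$, so that $|X\|\cdot\||\le1$ a.e. The balls $B_r(x)$ have measure $|B_1|r^Q$, and $B_r=B_r(0)$. For compactly supported $f$ we have the Sobolev inequality $\|f\|_{Q/(Q-1)}\le c\|Xf\|_1$. If $V$ is locally Lipschitz in the Euclidean sense and $\phi\ge0$ is a Borel function, the coarea formula reads
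\begin{equation}\label{coarea}
\int\phi(x,V(x))|XV|\,dx=\int_\R\int\phi(x,\mu)\,d|X\chi_{\{V>\mu\}}|\,d\mu .
\end{equation}

The projection $\pi:\G\to\fg_1$ is a $1$-Lipschitz homomorphism. A \emph{direction} is a unit vector $\nu\in\fg_1$. We set
\[
t_\nu(x)=\langle\pi x,\nu\rangle,\qquad \PP_\nu=\{t_\nu=0\},\qquad D_r=B_r\cap\PP_\nu .
\]
Then $Xt_\nu=\nu$, and the vertical hyperplane $\PP_\nu$ is a normal subgroup. The curves $\tau\mapsto x\exp(\tau\nu)$ will be called \emph{$\nu$-lines}. Each point is uniquely written as $x=p\exp(\tau\nu)$ with $p\in\PP_\nu$ and $\tau=t_\nu(x)$. In these coordinates $X_\nu=\partial_\tau$ and $dx=dp\,d\tau$, where $dp$ is a bi-invariant measure on $\PP_\nu$. The measure of $D_r$ is comparable to $r^{Q-1}$, uniformly in $\nu$, and
\begin{equation}\label{cyl}
B_r\subset\{p\exp(\tau\nu):p\in D_{2r},\ |\tau|<r\}\subset B_{3r}.
\end{equation}

\begin{definition}
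A direction $\nu$ is \emph{nondegenerate} if $[\nu^\perp,\nu^\perp]=\fg_2$, where $\nu^\perp$ is the orthogonal complement in $\fg_1$. Otherwise it is \emph{degenerate}.
\end{definition}

Degenerate directions exist exactly when some linear functional $\lambda$ on $\fg_2$ makes the form $\lambda([\cdot,\cdot])$ on $\fg_1$ have rank two, that is, when there is a graded homomorphism of $\G$ onto $\HH^1$. Groups without degenerate directions are called plentiful in \cite{PSV} (in step two) and hypergenerated in \cite{LNR}. The next lemma is of the kind proved in \cite{LNR}; we need its uniformity in $\nu$.

\begin{lemma}\label{paths}
Let $\nu_0$ be nondegenerate. There are a neighborhood $\mathcal N=-\mathcal N$ of $\pm\nu_0$ and a constant $K$ with the following property. For $\nu\in\mathcal N$, $\PP_\nu$ is a Carnot group with first layer $\nu^\perp$, and each $p\in\PP_\nu$ is joined to $0$ by a horizontal curve in $\PP_\nu$ of length at most $K\|p\|$.
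\end{lemma}

\begin{proof}
The subalgebra $\mathfrak h$ generated by $\nu_0^\perp$ contains $\fg_2\supset[\nu_0,\nu_0^\perp]$, so it is invariant under $\operatorname{ad}\nu_0$. Then $\R\nu_0+\mathfrak h$ is a subalgebra containing $\fg_1$, whence $\mathfrak h=\nu_0^\perp\oplus\fg_2\oplus\dots\oplus\fg_s$. Choose a basis $\{Y_i\}$ of $\nu^\perp$ depending continuously on $\nu$, and iterated brackets of the $Y_i$ which form bases of $\fg_2,\dots,\fg_s$ at $\nu=\nu_0$. For $\nu$ near $\nu_0$ they are still bases, with bounded dual bases.

By dilation, let $\|p\|=1$. A group commutator of $j$ elements $\exp(\tau_iY_i)$ equals the exponential of the corresponding bracket, modulo the layers higher than $j$. Multiplying $p$ by such commutators, we cancel its components in $\fg_1,\fg_2,\dots,\fg_s$ one after the other. This writes $p$ as a product of a bounded number of factors $\exp(\tau Y_i)$ with bounded $\tau$.
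\end{proof}

\subsection{Assumptions and known results about minimizers}

\begin{definition}
A function $u\in HW^{1,2}_{loc}(\Omega)$ with $|u|\le1$ is a \emph{minimizer} in $\Omega$ if $J(u;\Omega')\le J(u+\phi;\Omega')$ for all $\Omega'\Subset\Omega$ and $\phi\in C_0^\infty(\Omega')$. It is \emph{one-dimensional} if $u=g(t_\nu+a)$ for some direction $\nu$ and $a\in\R$, where $g=\tanh$. Its \emph{flatness} in $B_R$ is
\[
\mathcal E(u,\nu,R)=\frac1{|B_R|}\int_{B_R}|u-\sgn t_\nu|\,dx .
\]
\end{definition}

Here $HW^{1,2}$ is the space of $u\in L^2$ with $Xu\in L^2$. By density, bounded $\phi\in HW^{1,2}$ with compact support are also admissible. Throughout the paper
\[
\rho=(g')^2=2W(g),\qquad \Phi(v)=\int_{-1}^v(1-\sigma^2)\,d\sigma,\qquad \Gamma=\Phi\circ g,
\]
so that $g''=W'(g)$, $\Gamma'=\rho$ and $\int_\R\rho=4/3$.

Parts (i) and (ii) of the next theorem follow from the interior estimates of \cite{F} by bootstrap. Parts (iii) and (iv) are due to Bony \cite{B}; see also \cite{BLU}.

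\begin{theorem}\label{known}
(i) A distributional solution of (\ref{AC}) with $|u|\le1$ is smooth. At distance at least $1$ from the boundary, $|X_{i_1}\cdots X_{i_k}u|\le c(k,\G)$. If $f$ is the difference of two such solutions in $B_4(x)$, then $|X_if|+|X_iX_jf|\le c\sup_{B_4(x)}|f|$ in $B_2(x)$.

(ii) Harmonic functions for a sub-Laplacian on a Carnot group are smooth, and their derivatives on compact subsets are bounded by multiples of their supremum norm.

(iii) Every point of a Carnot group has arbitrarily small neighborhoods in which the Dirichlet problem for the sub-Laplacian is solvable for all continuous data.

(iv) A smooth solution $f\ge0$ of $\Delta f=b(x)f$ in a connected open set, with $b$ bounded, is positive or identically zero.
\end{theorem}

In particular, a minimizer in a ball satisfies $|u|<1$ unless $u\equiv\pm1$. The following criterion is the calibration argument of \cite{AAC}.

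\begin{lemma}\label{field}
Let $\mathcal U(x,\tau)$ be smooth on $\G\times\R$ and solve (\ref{AC}) for each $\tau$. If $\partial_\tau\mathcal U>0$ and $\mathcal U\to\pm1$ pointwise as $\tau\to\pm\infty$, then $u=\mathcal U(\cdot,0)$ is a minimizer in $\G$.
\end{lemma}

\begin{proof}
After truncating at $\pm1$ and taking convex combinations with $u$, we need only consider Lipschitz competitors $v$ with $|v|<1$. Then $v(x)=\mathcal U(x,\tau(x))$ with $\tau$ Lipschitz and compactly supported. Let $Z_i(x)=\int_0^{\tau(x)}\partial_\sigma\mathcal U\,X_i\mathcal U(x,\sigma)\,d\sigma$. The equation gives
\[
\tfrac12|Xv|^2+W(v)-\tfrac12|Xu|^2-W(u)=\sum_iX_iZ_i+\tfrac12(\partial_\tau\mathcal U)^2|X\tau|^2,
\]
and it remains to integrate.
\end{proof}

We will use twice the elementary fact that, given $A,M\ge1$, there is $y_*\in(0,1)$ such that for nonnegative sequences
\begin{equation}\label{iter}
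y_0\le y_*,\quad y_{i+1}\le A^{i+1}y_i^{1+1/M}\ \text{ for all }i\quad\Longrightarrow\quad y_i\to0 .
\end{equation}
The first application is a form of the density estimates of \cite{CC}, \cite{BV1}, which we need in a general group.

\begin{lemma}\label{clean}
Let $u$ be a minimizer in $B_R(x)$. Then $J(u;B_r(x))\le cr^{Q-1}$ for $1\le r\le R-2$. Moreover, there are $c_*,R_*>0$ such that $u(x)\le-3/4$ whenever $R\ge R_*$ and $\int_{B_R(x)}(1+u)\le c_*R^Q$.
\end{lemma}

\begin{proof}
Let $x=0$ and $v=1+u$. Since $|\Delta v|\le4v$, we have Caccioppoli's inequality $\int\zeta^2|Xv|^2\le c\int(\zeta^2+|X\zeta|^2)v^2$. Also $W(u)\le2v^2$. Comparing $u$ with $u-\zeta v$, where $\zeta$ is a cutoff between $B_r$ and $B_{r+1}$, we get
\[
J(u;B_r)\le c\int_{B_{r+1}\setminus B_r}(|Xv|^2+v^2)\le c\int_{B_{r+2}\setminus B_{r-1}}v^2 .
\]
This proves the first assertion. For $R/2\le r'<r\le R$ it follows that
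\[
J(u;B_{r'})\le\frac{cR}{(r-r')^2}\int_{B_r}v^2 ;
\]
indeed, we average over the radii if $r-r'\ge4$, and use Caccioppoli's inequality directly otherwise. Now $\Phi(u)\le v^2\le c(\Phi(u)^{Q/(Q-1)}+W(u))$ and $|X\Phi(u)|\le\frac12|Xu|^2+W(u)$. Let $y_i=R^{-Q}\int_{B_{r_i}}v^2$ with $r_i=(1+2^{-i})R/2$. The Sobolev inequality, applied to $\Phi(u)$ times a cutoff, gives
\[
y_{i+1}\le c^{i+1}\big(y_i^{Q/(Q-1)}+R^{-1}y_i\big).
\]
If $y_i>R^{-Q-1}$ for all $i$ and $c_*$ is small, this contradicts (\ref{iter}) with $M=Q+1$. Hence $\int_{B_{R/2}}v^2\le1/R$. As $|Xv|\le c$, we get $v(0)\le1/4$ for large $R$.
\end{proof}

\begin{remark}\label{sign}
For a minimizer in $\G$, the energy bound shows that the mean of $1-|u|$ over $B_R$ tends to $0$. So if $u$ has the sign of $t_\nu$ in $B_R\cap\{|t_\nu|>\eps R\}$, then $\mathcal E(u,\nu,R)\le c\eps+o(1)$ as $R\to\infty$.
\end{remark}

\subsection{Statement of the results}\label{sec:results}

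Our main result is the following.

\begin{theorem}\label{main}
Let $\nu$ be a direction in a Carnot group $\G$.

(i) If $\nu$ is nondegenerate, there is $\eps>0$ such that every minimizer $u$ in $\G$ with $\liminf_{R\to\infty}\mathcal E(u,\nu,R)<\eps$ is one-dimensional.

(ii) If $\nu$ is degenerate, then for every $\eps>0$ there is a minimizer $u$ in $\G$ with $\limsup_{R\to\infty}\mathcal E(u,\nu,R)<\eps$ which is not one-dimensional.
\end{theorem}

Part (ii) is proved in Section 6. Part (i) will be deduced from a local estimate.

\begin{theorem}\label{local}
Let $\nu_0$ be nondegenerate and $0<\alpha<1$. There are $\eps_0,R_0,c>0$, depending on $\G,\nu_0,\alpha$, such that the following holds. Let $u$ be a minimizer in $B_R$, with $R\ge R_0$ and $\mathcal E(u,\nu_0,R)\le\eps_0$. Then $\Sigma=\{u=0\}\cap B_{R/2}$ is not empty and $Xu\ne0$ on $\Sigma$. Setting $\mathbf n=Xu/|Xu|$ and $\ell_x(y)=\langle\mathbf n(x),\pi y-\pi x\rangle$, we have
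\begin{equation}\label{est1}
|u(y)-g(\ell_x(y))|\le cR^{-\alpha}(1+d(x,y))^{1+\alpha}\qquad(x\in\Sigma,\ y\in B_R),
\end{equation}
and, for $x,y\in\Sigma$,
\begin{equation}\label{est2}
|\mathbf n(x)-\mathbf n(y)|\le cR^{-\alpha}d(x,y)^\alpha,\qquad|\ell_x(y)|\le cR^{-\alpha}d(x,y)^{1+\alpha}.
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} (i) from Theorem \ref{local}]
Take $\nu_0=\nu$, $\alpha=1/2$ and $\eps=\eps_0$. Theorem \ref{local} applies along a sequence $R_k\to\infty$. In particular $u$ has a zero $x$, which lies in $B_{R_k/2}$ for large $k$. Letting $k\to\infty$ in (\ref{est1}) we get $u=g(\ell_x)$.
\end{proof}

We point out two consequences. The first one replaces the slab of \cite{BP}, \cite{BL1} by a region of sublinear width.

\begin{corollary}
Let $\nu$ be nondegenerate. Let $u$ be a minimizer in $\G$ whose zero set is not empty and satisfies $t_\nu(x)=o(\|x\|)$ at infinity. Then $u=g(\pm t_\nu+a)$. The minimality assumption holds, in particular, for a solution of (\ref{AC}) such that, for some $Y\in\fg$ and every $x$, the function $\tau\mapsto u(\exp(\tau Y)x)$ has positive derivative and limits $\pm1$ at $\pm\infty$.
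\end{corollary}

\begin{proof}
Let $C\supset B_1$ be bounded and convex. For each $\eps>0$ and large $R$, $u$ has constant sign on each of the convex sets $\delta_RC\cap\{\pm t_\nu>\eps R\}$. By Remark \ref{sign}, along some sequence $R_k\to\infty$ the mean of $|u-f|$ over $B_{R_k}$ tends to $0$, where $f$ is one of $\pm1$, $\pm\sgn t_\nu$. Lemma \ref{clean}, applied to $\pm u$ at a zero, excludes the constants. So $u$ is one-dimensional, and the condition on the zero set determines the direction. The last assertion is Lemma \ref{field}.
\end{proof}

\begin{corollary}
Suppose that $\HH^1$ is not a quotient of $\G$, and let $0<\alpha<1$. Let $u_k$ be minimizers of $\int\frac{\eps_k}2|Xu|^2+\frac1{\eps_k}W(u)$ in $\Omega$, with $\eps_k\to0$ and $u_k\to2\chi_E-1$ in $L^1_{loc}$. Then $|X\chi_E|$-almost every point has a neighborhood in which, for large $k$, the sets $\{u_k=0\}$ are smooth noncharacteristic hypersurfaces whose horizontal normals are $\alpha$-H\"older continuous, uniformly in $k$.
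\end{corollary}

\begin{proof}
By Lemma \ref{clean}, $X\Phi(u_k)$ is bounded in $L^1_{loc}$, so $E$ has locally finite perimeter. By the theorem of Ambrosio--Kleiner--Le Donne \cite{AKL}, for $|X\chi_E|$-a.e.\ $x$ the sets $\delta_{1/r}(x^{-1}E)$ converge in $L^1_{loc}$ to a vertical half-space along some sequence $r\to0$. For a suitable fixed $r$ and large $k$, Theorem \ref{local} then applies to $y\mapsto u_k(x\delta_{\eps_k}y)$ with $R=r/\eps_k$.
\end{proof}

\begin{remark}
The examples in Theorem \ref{main} (ii) have small but positive flatness at infinity. We do not know whether, for degenerate $\nu$, the stronger condition $\mathcal E(u,\nu,R)\to0$ implies one-dimensional symmetry.
\end{remark}

\textbf{Dependence of constants.} In Sections 3--5 we fix a nondegenerate $\nu_0$ and the set $\mathcal N$ of Lemma \ref{paths}. Constants may depend on $\G$, $\nu_0$ and the exponents $N,\alpha$ in the statements, but not on $u$, on the radius or on $\nu\in\mathcal N$. Each one-sided statement has a mirror version, obtained by changing $(u,\nu)$ into $(-u,-\nu)$, which we use without further mention.

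\section{Estimates on the height of the transition layer}

\begin{notation}
Let $L=g^{-1}(3/4)$ and $v^\sharp=\max\{-3/4,\min\{v,3/4\}\}$. We write $v\preceq w$ if $v^\sharp\le w^\sharp$. The \emph{core} of $u$ is the set $\{|u|<3/4\}$. If $u(x)=0$, the \emph{height} of $u$ in $B_r(x)$ is
\[
h_\nu(x,r)=\min\{\lambda_+-\lambda_-:\ g(t_\nu+\lambda_-)\preceq u\preceq g(t_\nu+\lambda_+)\text{ in }B_r(x)\}.
\]
When $\nu$ is understood we write $t=t_\nu$ and $\rho_\mu=\rho(t+\mu)$.
\end{notation}

In this definition $\lambda_-\le g^{-1}(u)-t\le\lambda_+$ on the core; in particular $\lambda_-\le-t(x)\le\lambda_+$. Note also that $h_{\nu'}(x,r)\le h_\nu(x,r)+2r|\nu-\nu'|$. The next two lemmas relate $\preceq$ to the usual order.

\begin{lemma}\label{tails}
Let $u$ be a minimizer in $B_r(x)$, $r\ge8$. Let $b$ be smooth, with $|b|\le1$, $|Xb|\le1$, $\Delta b\le W'(b)$ and $u\preceq b$ in $B_r(x)$. Then $f=(u-b)_+$ satisfies
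\[
\sup_{B_{r/2}(x)}f+\int_{B_{r/2}(x)}|Xf|^2\le ce^{-r/c}.
\]
\end{lemma}

\begin{proof}
Where $f>0$, the values $u,b$ are both at least $3/4$ or both at most $-3/4$. There $W''\ge1$, so $\Delta(u-b)\ge u-b$. Let $I(\sigma)=\int_{B_\sigma(x)}(|Xf|^2+f^2)$. We multiply by $\zeta^2f$, where $\zeta$ is a $1$-Lipschitz cutoff between $B_\sigma(x)$ and $B_{\sigma+1}(x)$, and find $I(\sigma)\le I(\sigma+1)-I(\sigma)$. Since $I(r-1)\le cr^Q$, we get $I(r/2+1)\le cr^Q2^{-r/2}$. The pointwise bound follows because $|Xf|\le c$.
\end{proof}

\begin{lemma}\label{core}
Let $\theta,\theta'\ge0$ and $r>\theta+\theta'+2L$. In $B_r(x)$, let $u$ be continuous with $u\preceq g(t+\theta)$, and let $\psi\ge t-\theta'$ be smooth with $X_\nu\psi\ge0$. If $u\le g(\psi)$ at the core points of $B_r(x)$, then $u(x)\preceq g(\psi(x))$.
\end{lemma}

\begin{proof}
The conclusion can only fail if $u(x)\ge3/4$ and $\psi(x)<L$. In that case $t(x)<L+\theta'$, so $u\le-3/4$ at $x\exp(-(\theta+\theta'+2L)\nu)$. On the $\nu$-line between these two points there is a core point $x'$ with $u(x')>g(\psi(x))\ge g(\psi(x'))$, a contradiction.
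\end{proof}

The nondegeneracy of $\nu_0$ enters this section only through the following inequalities. Their proof uses the translation argument of \cite{CS}.

\begin{lemma}\label{weighted}
There are $c,K_1\ge1$ with the following property. Let $\nu\in\mathcal N$ and $\mu\in\R$. Let $0\le f\le1$ and suppose that $Xf$ is a Radon measure. For $r\ge1+|\mu|$,
\begin{equation}\label{poinc}
\inf_{a\in\R}\int_{B_r}|f-a|\rho_\mu\,dx\le cr\int_{B_{K_1r}}\rho_\mu\,d|Xf| .
\end{equation}
If $f$ has compact support, then for every $r\ge1$
\begin{equation}\label{nash}
\int f^2\rho_\mu\,dx\le cr\int\rho_\mu\,d|Xf|+cr^{1-Q}\Big(\int f\rho_\mu\,dx\Big)^2 .
\end{equation}
\end{lemma}

\begin{proof}
By group convolution we may take $f$ smooth. By a left translation, which moves the center by $|\mu|$, we may take $\mu=0$. Write $f=f(p,\tau)$ and $\bar f(p)=\int_0^1f(p,\tau)\,d\tau$. We have $\int_\sigma^\infty\rho\le c\rho(\sigma)$ for $\sigma\ge0$, and $\int_{-\infty}^\sigma\rho\le c\rho(\sigma)$ for $\sigma\le1$. By Fubini's theorem, on every interval $I\supset(0,1)$,
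\begin{equation}\label{hardy}
\int_I|f(p,\tau)-\bar f(p)|\rho(\tau)\,d\tau\le c\int_I|X_\nu f(p,\tau)|\rho(\tau)\,d\tau .
\end{equation}
For $y\in\PP_\nu$ and $0<\tau<1$ we have $py\exp(\tau\nu)=p\exp(\tau\nu)y_\tau$, with $y_\tau\in\PP_\nu$ and $\|y_\tau\|\le\|y\|+2$. We integrate $Xf$ along the left translates of the curve from $0$ to $y_\tau$ given by Lemma \ref{paths}. Right translations by elements of $\PP_\nu$ preserve $t$ and $dp$. Therefore, for $1\le r\le\infty$,
\begin{equation}\label{transl}
\int_{D_{2r}}|\bar f(py)-\bar f(p)|\,dp\le c(\|y\|+1)\int_{B_{c(r+\|y\|)}}|Xf|\rho_0\,dx .
\end{equation}
To get (\ref{poinc}), let $a$ be the mean of $\bar f$ on $D_{2r}$, average (\ref{transl}) over $y\in D_{4r}$, and use (\ref{cyl}) and (\ref{hardy}).

For (\ref{nash}), let $f_r(p)$ be the mean of $\bar f(py)$ over $y\in D_r$. By (\ref{hardy}) and (\ref{transl}) on the whole group, $\int|f-f_r|\rho_0\le cr\int|Xf|\rho_0$. Moreover $f_r\le cr^{1-Q}\int f\rho_0$. We conclude from $f^2\le|f-f_r|+ff_r$.
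\end{proof}

We come to the main estimate of this section.

\begin{theorem}\label{harnack}
For each $N\ge1$ there are $\kappa,\eps_1\in(0,1)$ and $R_1$ such that the following holds. Let $u$ be a minimizer in $B_{2R}(x)$ with $u(x)=0$, and let $\nu\in\mathcal N$. If $R\ge R_1$, $R^{-N}\le\theta\le\eps_1R$ and $h_\nu(x,2R)\le\theta$, then
\[
h_\nu(x,2\kappa R)\le(1-\kappa)\theta .
\]
\end{theorem}

\begin{proof}
Let $x=0$. Choose $\lambda_-\le0\le\lambda_+$ with $\lambda_+-\lambda_-=\theta$ and $g(t+\lambda_-)\preceq u\preceq g(t+\lambda_+)$ in $B_{2R}$. Set
\[
V=\max\{\lambda_-,\min\{g^{-1}(u)-t,\lambda_+\}\},\qquad U=t+V,\qquad\tilde u=g(U),
\]
and let $\eta=e^{-\sqrt R}$, $r_0=R/(4K_1)$. In what follows $R$ is large.

\emph{Step 1: energy inequalities.} By Lemma \ref{tails}, $f=u-\tilde u$ satisfies $\sup_{B_R}|f|+\int_{B_R}|Xf|^2\le ce^{-R/c}$. It follows that
\begin{equation}\label{almost}
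J(\tilde u;B_R)\le J(v;B_R)+\eta
\end{equation}
whenever $|v|\le1$ and $v-\tilde u\in HW^{1,2}$ has compact support in $B_R$. Indeed, we may suppose $J(v;B_R)\le J(\tilde u;B_R)\le cR^Q$. We have $J(u;B_R)\le J(v+f;B_R)$, and subtracting $f$ changes each side by at most $cR^Qe^{-R/c}$.

The energy density of $\tilde u$ can be written in two ways:
\begin{equation}\label{density}
\tfrac12\rho(U)(1+|XU|^2)=\tfrac12\rho(U)|XV|^2+X_\nu\Gamma(U).
\end{equation}
Let $\phi$ be $d$-Lipschitz, with $\phi\ge\lambda_+$ outside a compact subset of $B_R$, and take $v=g(t+\min\{V,\phi\})$ in (\ref{almost}). The last term of (\ref{density}) has the same integral for $\tilde u$ and for $v$. Hence
\begin{align*}
\int_{\{V>\phi\}}\rho(U)(1+|XU|^2)&\le\int_{\{V>\phi\}}\rho(t+\phi)(1+|\nu+X\phi|^2)+2\eta,\\
\int_{\{V>\phi\}}\rho(U)|XV|^2&\le\int_{\{V>\phi\}}\rho(t+\phi)|X\phi|^2+2\eta .
\end{align*}
For $r\le R$ and $\lambda\le\lambda_+$ define
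\[
a(\mu,r)=\int_{B_r\cap\{V>\mu\}}\rho_\mu,\qquad
F(\lambda,r)=\int_\lambda^{\lambda_+}a(\mu,r)\,d\mu=\int_{B_r}\big(\Gamma(U)-\Gamma(t+\lambda)\big)_+ .
\]
By (\ref{cyl}), $a(\mu,r)\le cR^{Q-1}$. Given $\lambda<\lambda'\le\lambda_+$ and $r'<r\le R$, choose
\[
\phi(x)=\mu+(\lambda_+-\lambda)\min\Big\{1,\frac{2(\|x\|-r')_+}{r-r'}\Big\}
\]
and average over $\mu\in(\lambda,\lambda')$. The set $\{V>\phi\}$ lies in $B_r$ and contains $S=B_{r'}\cap\{V>\lambda'\}$. Also $\int_\lambda^{\lambda'}\chi_{\{V>\phi\}}\rho(t+\phi)\,d\mu\le(\Gamma(U)-\Gamma(t+\lambda))_+$. With $P=(\lambda_+-\lambda)/(r-r')$ we obtain
\begin{align}
\int_S\rho(U)(1+|XU|^2)&\le c(1+P^2)\frac{F(\lambda,r)}{\lambda'-\lambda}+2\eta,\label{C1}\\
\int_S\rho(U)|XV|^2&\le4P^2\frac{F(\lambda,r)}{\lambda'-\lambda}+2\eta .\label{C2}
\end{align}
Finally, let $\zeta$ be a cutoff function in $B_R$. Integrating $X_\nu$ of $\zeta(\Gamma(U)-\Gamma(t+\mu))_+$ and of $\zeta(\Gamma(t+\mu)-\Gamma(U))_+$, we find
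\begin{align}
\int_{\{V>\mu\}}\zeta\rho_\mu&=\int_{\{V>\mu\}}\zeta\rho(U)X_\nu U+\int X_\nu\zeta\,\big(\Gamma(U)-\Gamma(t+\mu)\big)_+,\label{I1}\\
\int_{\{V<\mu\}}\zeta\rho_\mu&=\int_{\{V<\mu\}}\zeta\rho(U)X_\nu U-\int X_\nu\zeta\,\big(\Gamma(t+\mu)-\Gamma(U)\big)_+.\label{I2}
\end{align}

\emph{Step 2: from measure to height.} We claim that there is $y_*>0$ such that, if $R^{-N-1}\le\omega\le\theta$ and
\begin{equation}\label{small}
F(\lambda_+-\omega,r_0)\le y_*\omega R^{Q-1},
\end{equation}
then $u\preceq g(t+\lambda_+-\omega/4)$ in $B_{r_0/4}$.

Let $M=Q+(Q+1)(N+2)$ and
\[
\lambda_i=\lambda_+-(1+2^{-i})\frac\omega2,\qquad r_i=(1+2^{-i})\frac{r_0}2,\qquad y_i=\frac{F(\lambda_i,r_i)}{\omega R^{Q-1}} .
\]
The $y_i$ are nonincreasing and $y_0\le y_*<1$. Suppose that $y_i>R^{-M}$ for all $i$. Then $\eta\le(\omega/R)^2y_i$. Let $r'=(r_i+r_{i+1})/2$ and $S=B_{r'}\cap\{V>\lambda_{i+1}\}$. From (\ref{C1}), (\ref{C2}) and the Cauchy--Schwarz inequality,
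\[
\int_S\rho(U)(1+|XU|^2)\le c^{i+1}y_iR^{Q-1},\qquad\int_S\rho(U)|XV|\le c^{i+1}y_i\omega R^{Q-2}.
\]
Let $\zeta$ be a cutoff between $B_{r_{i+1}}$ and $B_{r'}$, with $|X\zeta|\le c2^i/R$. For $\lambda_{i+1}<\mu<\lambda_+$ set $f_\mu=\zeta\chi_{\{V>\mu\}}$. By (\ref{I1}) and by (\ref{coarea}), respectively,
\[
\int f_\mu\rho_\mu\le c^{i+1}y_iR^{Q-1},\qquad
\int_{\lambda_{i+1}}^{\lambda_+}\int\rho_\mu\,d|Xf_\mu|\,d\mu\le c^{i+1}y_i\omega R^{Q-2}.
\]
In the second bound we have used that $\rho_\mu=\rho(U)$ on $\{V=\mu\}$. We apply (\ref{nash}) to $f_\mu$ with $r=Ry_i^{1/M}\ge1$ and integrate in $\mu$. Since $a(\mu,r_{i+1})\le\int f_\mu^2\rho_\mu$ and $M\ge Q$, this gives
\[
y_{i+1}\le c^{i+1}\big(y_i^{1+1/M}+y_i^{2-(Q-1)/M}\big)\le2c^{i+1}y_i^{1+1/M}.
\]
If $y_*$ is chosen as in (\ref{iter}), then $y_i\to0$, a contradiction. Therefore $F(\lambda_+-\omega/2,r_0/2)\le R^{Q-M}$.

The integrand $(\Phi(\tilde u)-\Gamma(t+\lambda_+-\omega/2))_+$ is bounded and has bounded horizontal gradient. So in $B_{r_0/4}$ it is at most $cR^{(Q-M)/(Q+1)}$, and consequently
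\begin{equation}\label{point}
\Phi(u)\le\Gamma(t+\lambda_+-\omega/2)+cR^{-N-2}\quad\text{in }B_{r_0/4}.
\end{equation}
If the claim failed at some point, then $\sigma=\max\{t+\lambda_+-\omega/4,-L\}$ would satisfy $|\sigma|\le L$ and $u>g(\sigma)$ there. Then
\[
\Phi(u)-\Gamma(t+\lambda_+-\omega/2)\ge\Gamma(\sigma)-\Gamma(\sigma-\omega/4)\ge c^{-1}R^{-N-1},
\]
against (\ref{point}). The claim is proved.

\emph{Step 3: choice of a level.} Let $R^{-N-1}\le\omega\le2\theta$. Use (\ref{C1}) and (\ref{C2}) with $\lambda=\lambda_+-2\omega$, $\lambda'=\lambda_+-\omega$, $r=R$, $r'=R/2$. For $\omega=2\theta$ the set $S$ is all of $B_{R/2}$. Thus
\begin{equation}\label{global}
\int_{B_{R/2}}\rho(U)\le cR^{Q-1},\qquad\int_{B_{R/2}\cap\{V>\lambda_+-\omega\}}\rho(U)|XV|^2\le c\omega^2R^{Q-3}.
\end{equation}
Let $\zeta$ be a cutoff between $B_{r_0}$ and $B_{2r_0}$. Pick $\mu_0$ in the middle third of $[\lambda_-,\lambda_+]$ such that $\{V=\mu_0\}$ is a null set. If $\eps_1$ is small, then $\int\zeta\rho_{\mu_0}\ge4c_1R^{Q-1}$ with $c_1>0$. Changing $(u,\nu)$ into $(-u,-\nu)$ if necessary, we may assume $\int_{\{V<\mu_0\}}\zeta\rho_{\mu_0}\ge2c_1R^{Q-1}$.

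Since $X_\nu U=1+X_\nu V$, formulas (\ref{I2}) and (\ref{global}) give
\[
\Big|\int_{\{V<\mu\}}\zeta\rho_\mu-\int_{\{V<\mu\}}\zeta\rho(U)\Big|\le c\theta R^{Q-2}\qquad(\lambda_-\le\mu\le\lambda_+).
\]
The second integral is nondecreasing in $\mu$. So, for small $\eps_1$, the first one is at least $c_1R^{Q-1}$ for every $\mu\in[\mu_0,\lambda_+]$. Recalling that $a(\mu,2r_0)\le cR^{Q-1}$, we deduce from (\ref{poinc}) on $B_{2r_0}$ that
\begin{equation}\label{reliso}
a(\mu,r_0)\le cR\int_{B_{R/2}}\rho_\mu\,d|X\chi_{\{V>\mu\}}|\qquad\text{for a.e. }\mu\in[\mu_0,\lambda_+].
\end{equation}
Fix $\sigma\in(0,1/3)$ and an integer $m$, and let $\omega_j=\sigma^j\theta$. For large $R$ we have $\omega_m\ge R^{-N-1}$. The sets
\[
A_j=B_{R/2}\cap\{\lambda_+-\omega_j<V<\lambda_+-\omega_{j+1}\},\qquad1\le j\le m,
\]
are disjoint, so $\int_{A_j}\rho(U)\le cR^{Q-1}/m$ for some $j$. By (\ref{reliso}), (\ref{coarea}) and (\ref{global}),
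\[
F(\lambda_+-\omega_j,r_0)\le c\omega_{j+1}R^{Q-1}+cR\int_{A_j}\rho(U)|XV|\le c(\sigma+m^{-1/2})\omega_jR^{Q-1}.
\]
We choose $\sigma$ and $m$ so that $c(\sigma+m^{-1/2})\le y_*$. Then (\ref{small}) holds with $\omega=\omega_j$, and Step 2 gives the theorem with $\kappa=\min\{\sigma^m/4,1/(32K_1)\}$.
\end{proof}

\section{Approximation by solutions of an equation with constant coefficients}

In this section $\PP=\PP_{\nu_0}$, the discs $D_r$ are those of $\PP$, and $\Delta_0=\sum_jY_j^2$, where $\{Y_j\}$ is an orthonormal basis of $\nu_0^\perp$. By Lemma \ref{paths}, $\Delta_0$ is a sub-Laplacian on the Carnot group $\PP$. The next theorem plays the role of \cite[Theorem 3.1]{ZBN}.

\begin{theorem}\label{approx}
Let $u_k$ be minimizers in $B_{R_k}$ with $u_k(0)=0$ and with heights $h_{\nu_k}(0,R_k)\le\theta_k$. Assume that
\[
\nu_k\to\nu_0,\qquad R_k\to\infty,\qquad\eps_k:=\theta_k/R_k\to0,\qquad\theta_k\ge R_k^{-N}.
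\]
Set $V_k=g^{-1}(u_k)-t_{\nu_k}$. Then there are a subsequence and a smooth function $v$ on $D_{1/3}$, with $\Delta_0v=0$, $|v|\le1$ and $v(0)=0$, such that the following holds. If $x_k$ are core points of $u_k$ and $\delta_{1/R_k}x_k\to p\in B_{1/3}$ along any further subsequence, then $p\in\PP$ and $V_k(x_k)/\theta_k\to v(p)$.
\end{theorem}

\begin{proof}
\emph{Step 1: compactness.} On the core of $u_k$ we have $|V_k|\le\theta_k$ and $|t_{\nu_k}|\le\theta_k+L$. Passing to a subsequence, the closures of the sets
\[
\{(\delta_{1/R_k}x,V_k(x)/\theta_k):x\in B_{R_k},\ |u_k(x)|<3/4\}
\]
converge in the Hausdorff distance to a set $\mathcal S\subset\PP\times[-1,1]$ containing $(0,0)$.

Let $p\in D_{1/3}$. On the $\nu_k$-line through $\delta_{R_k}p$ there is a zero $x_k$ of $u_k$ with $|t_{\nu_k}(x_k)|\le\theta_k$, and $\delta_{1/R_k}x_k\to p$. So $\mathcal S$ has a point over $p$. For fixed $j$ and large $k$ we can apply Theorem \ref{harnack} $j$ times at $x_k$, with exponent $N+1$, and we get $h_{\nu_k}(x_k,\kappa^jR_k/2)\le(1-\kappa)^j\theta_k$. Hence the last coordinate of the points of $\mathcal S$ over $B_{\kappa^j/2}(p)$ varies by at most $(1-\kappa)^j$. Thus, over $D_{1/3}$, $\mathcal S$ is the graph of a continuous function $v$, which has the stated convergence property.

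\emph{Step 2: barriers.} We show that there is no smooth $\varphi$ such that $v-\varphi$ has a local maximum at some $p\in D_{1/3}$ and $\Delta_0\varphi(p)<0$. Suppose there is one. We may assume that the maximum is strict and equal to $0$. Extend $\varphi$ so that it is constant on $\nu_0$-lines. Then $\Delta\varphi(p)<0$.

For $(\eps,\nu)$ near $(0,\nu_0)$ consider the noncharacteristic Cauchy problem
\[
X_{\nu_0}\psi=\Big(1-\sum_j(Y_j\psi)^2\Big)^{1/2},\qquad\psi=t_\nu+\eps\varphi\ \text{ on }\PP .
\]
By the method of characteristics it has a unique smooth solution $\psi(x;\eps,\nu)$ in a fixed neighborhood of $p$, depending smoothly on the parameters. We have $\psi(\cdot;0,\nu)=t_\nu$. The derivative $\partial_\eps\psi(\cdot;0,\nu_0)$ is annihilated by $X_{\nu_0}$ and equals $\varphi$ on $\PP$, so it is $\varphi$. Consequently
\[
\varphi_k:=\eps_k^{-1}\big(\psi(\cdot;\eps_k,\nu_k)-t_{\nu_k}\big)\to\varphi\quad\text{in }C^2\text{ near }p.
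\]
Let $\Psi_k=t_{\nu_k}+\theta_k\varphi_k\circ\delta_{1/R_k}$. For a small fixed $r$ and large $k$,
\begin{equation}\label{barrier}
|X\Psi_k|=1,\qquad X_{\nu_k}\Psi_k>0,\qquad\Delta\Psi_k\le-c_2\theta_kR_k^{-2}\qquad\text{in }\delta_{R_k}B_{2r}(p),
\end{equation}
where $c_2>0$ depends on $\varphi$. In particular $g(\Psi_k+\lambda)$ is a supersolution of (\ref{AC}) for every $\lambda$.

As the maximum is strict, there is $\sigma>0$ such that $v\le\varphi-3\sigma$ at the points of $\PP$ whose distance from $p$ lies in $[r/2,2r]$. By Step 1, for large $k$ we have $u_k\le g(\Psi_k-2\sigma\theta_k)$ at the core points of $\delta_{R_k}(B_{2r}(p)\setminus B_{r/2}(p))$. Let $\mathcal B_k=\delta_{R_k}\overline{B_r(p)}$ and $\eta_k=e^{-\sqrt{R_k}}$. Since $\theta_k+L=o(R_k)$, Lemma \ref{core} gives $u_k\preceq g(\Psi_k-2\sigma\theta_k)$ within distance $rR_k/4$ of $\partial\mathcal B_k$. By Lemma \ref{tails},
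\begin{equation}\label{bdry}
u_k\le g(\Psi_k-2\sigma\theta_k)+\eta_k\quad\text{on }\partial\mathcal B_k .
\end{equation}
At the zeros $x_k$ of Step 1 we have $\Psi_k(x_k)=\theta_k\varphi_k(\delta_{1/R_k}x_k)-V_k(x_k)=o(\theta_k)$. Since $\theta_k\ge R_k^{-N}$, it follows that $g(\Psi_k(x_k)-\sigma\theta_k)+\eta_k<0=u_k(x_k)$ for large $k$.

Let $\lambda$ be the least number such that $u_k\le b+\eta_k$ in $\mathcal B_k$, where $b=g(\Psi_k+\lambda)$. Then $\lambda>-\sigma\theta_k$, and by (\ref{bdry}) equality holds at an interior point. At that point
\[
0\le\Delta(b-u_k)=(1-b^2)\Delta\Psi_k+W'(b)-W'(b+\eta_k).
\]
If $|b|\ge4/5$, the right-hand side is negative, because $W''>0$ on $[b,b+\eta_k]$. If $|b|<4/5$, it is at most $-\frac13c_2R_k^{-N-2}+c\eta_k$, which is negative too. This is a contradiction.

\emph{Step 3: conclusion.} Let $D\Subset D_{1/3}$ be a neighborhood as in Theorem \ref{known} (iii), and let $\hat v$ be $\Delta_0$-harmonic in $D$ and equal to $v$ on $\partial D$. If $v>\hat v$ somewhere, then $\varphi=\hat v-\sigma\,t_{Y_1}^2$, with $\sigma>0$ small, contradicts Step 2, since $\Delta_0\varphi=-2\sigma$. The mirror argument gives $v\ge\hat v$. So $v$ is smooth and $\Delta_0v=0$.
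\end{proof}

The interior bounds for $v$ now pass to $u$.

\begin{corollary}\label{improve}
Let $0<\beta<1$ and $N\ge1$. There are $\vartheta,\eps_2\in(0,1)$, $R_2$ and $c$ such that the following holds. Let $u$ be a minimizer in $B_R(x)$ with $u(x)=0$, and suppose
\[
R\ge R_2,\qquad|\nu-\nu_0|\le\eps_2,\qquad R^{-N}\le\theta\le\eps_2R,\qquad h_\nu(x,R)\le\theta .
\]
Then there is a direction $\nu'$ with $|\nu'-\nu|\le c\theta/R$ and $h_{\nu'}(x,\vartheta R)\le\vartheta^{1+\beta}\theta$.
\end{corollary}

\begin{proof}
The coordinates of $p$ in the layers $\fg_2,\dots,\fg_s$ are $O(\|p\|^2)$ near $0$. By Theorem \ref{known} (ii) and Taylor's formula, there is $C_0\ge1$ such that every $\Delta_0$-harmonic $v$ in $D_{1/3}$ with $|v|\le1$ and $v(0)=0$ satisfies
\[
|v(p)-\langle\xi,\pi p\rangle|\le C_0\|p\|^2\quad\text{in }D_{1/3}
\]
for some $\xi\in\nu_0^\perp$ with $|\xi|\le C_0$. Fix $\vartheta<1/8$ with $10C_0\vartheta^2\le\vartheta^{1+\beta}$, and take $c=C_0+1$.

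If no $\eps_2,R_2$ work, then after left translations we have a sequence of counterexamples as in Theorem \ref{approx}. Let $v$ be the limit, let $\xi$ be as above, and set
\[
\nu_k'=\frac{\nu_k+\eps_k\xi}{|\nu_k+\eps_k\xi|}=\nu_k+\eps_k\xi+o(\eps_k).
\]
In $B_{R_k}$ we have $t_{\nu_k'}(x)=t_{\nu_k}(x)+\theta_k\langle\xi,\pi\delta_{1/R_k}x\rangle+o(\theta_k)$. Hence, for large $k$,
\[
|g^{-1}(u_k)-t_{\nu_k'}|\le5C_0\vartheta^2\theta_k
\]
at the core points of $B_{2\vartheta R_k}$. Lemma \ref{core} and its mirror version, with $\psi=t_{\nu_k'}\pm5C_0\vartheta^2\theta_k$, give $h_{\nu_k'}(0,\vartheta R_k)\le10C_0\vartheta^2\theta_k$. This contradicts the choice of the sequence.
\end{proof}

\section{$C^{1,\alpha}$ estimate on the zero set}

Corollary \ref{improve} cannot be iterated down to the unit scale, because it needs $\theta\ge R^{-N}$. We stop at a small power of the initial radius, and we absorb the loss by working with an exponent $\beta>\alpha$.

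\medskip

\begin{proof}[Proof of Theorem \ref{local}]
Fix $\beta\in(\alpha,1)$, $\gamma=(\beta-\alpha)/2$ and $N=1/\gamma$. Let $\vartheta,\eps_2,R_2$ be given by Corollary \ref{improve}, and let $\eps>0$ be small.

Let $y\in B_{3R/4}$ with $t_{\nu_0}(y)\le-\eps R/12$. If $\eps_0$ is small and $R_0$ is large in terms of $\eps$, Lemma \ref{clean} applies in $B_{\eps R/12}(y)$ and gives $u(y)\le-3/4$. In the same way $u(y)\ge3/4$ if $t_{\nu_0}(y)\ge\eps R/12$. So $\Sigma$ meets the $\nu_0$-line through $0$, and for every $x\in\Sigma$
\[
h_{\nu_0}(x,R/4)\le\eps R/6+2L\le\eps R/4 .
\]
Fix $x\in\Sigma$. Let $r_j=\vartheta^jR/4$ and $\theta_j=\eps\vartheta^{j\beta}r_j$, and let $m$ be the last index with $r_m\ge R^\gamma$. For $j\le m$ and large $R$ we have $r_j\ge R_2$ and $\theta_j\ge R^{-1}\ge r_j^{-N}$. By induction, Corollary \ref{improve} yields directions $\nu_1,\dots,\nu_m$ with
\[
h_{\nu_j}(x,r_j)\le\theta_j,\qquad|\nu_j-\nu_{j-1}|\le c\eps\vartheta^{(j-1)\beta}.
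\]
Here $\eps$ is chosen so small that $\eps\le\eps_2$ and $c\eps/(1-\vartheta^\beta)\le\eps_2$. Since $r_m<R^\gamma/\vartheta$, we have $\theta_m\le cR^{2\gamma-\beta}=cR^{-\alpha}$. Also $|\nu_j-\nu_m|\le c(r_j/R)^\beta$. Therefore
\begin{equation}\label{allscales}
h_{\nu_m}(x,r)\le cR^{-\alpha}r^{1+\alpha}\qquad(1\le r\le R/4).
\end{equation}

Let $\ell=t_{\nu_m}-t_{\nu_m}(x)$. We apply Lemma \ref{tails} to the barriers $g(\ell\pm h_{\nu_m}(x,r))$ with $r=\max\{r_m,3d(x,y)\}$, noting that $e^{-r_m/c}\le R^{-\alpha}$. For $d(x,y)\le R/12$ this gives
\[
|u(y)-g(\ell(y))|\le cR^{-\alpha}(1+d(x,y))^{1+\alpha}.
\]
By Theorem \ref{known} (i), the function $U=g^{-1}(u)$ then satisfies
\begin{equation}\label{unit}
|XU-\nu_m|+|X_iX_jU|\le cR^{-\alpha}\quad\text{in }B_2(x).
\end{equation}
In particular $Xu(x)\ne0$ and $|\mathbf n(x)-\nu_m|\le cR^{-\alpha}$. So we may replace $\nu_m$ by $\mathbf n(x)$ in (\ref{allscales}), and (\ref{est1}) follows for $d(x,y)\le R/12$. For larger distances both (\ref{est1}) and (\ref{est2}) are trivial.

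It remains to prove (\ref{est2}) for $x,y\in\Sigma$ with $r=d(x,y)\le R/12$. If $r\le1$, we integrate (\ref{unit}) along a geodesic and use $U(x)=U(y)=0$. This gives the two bounds $cR^{-\alpha}r$ and $cR^{-\alpha}r^2$. If $r>1$, then (\ref{allscales}) shows that $|\ell_x(y)|$, $h_{\mathbf n(x)}(y,r)$ and $h_{\mathbf n(y)}(y,r)$ are all at most $\theta:=cR^{-\alpha}r^{1+\alpha}$. Suppose $\mathbf n(x)\ne\mathbf n(y)$, and let $e$ be the unit vector along $\mathbf n(y)-\mathbf n(x)$. Then
\[
\langle e,\mathbf n(y)\rangle=-\langle e,\mathbf n(x)\rangle=\tfrac12|\mathbf n(y)-\mathbf n(x)| .
\]
If $r|\mathbf n(y)-\mathbf n(x)|>4\theta$, the two height bounds force $u$ to be both positive and negative at $y\exp(re/2)$. Hence $|\mathbf n(y)-\mathbf n(x)|\le4\theta/r$, and the proof is complete.
\end{proof}

\section{Flat minimizers in degenerate directions}

Let $\nu$ be degenerate, and let $\lambda\ne0$ be a linear functional on $\fg_2$ vanishing on $[\nu^\perp,\nu^\perp]$. We can choose the orthonormal basis and normalize $\lambda$ so that $X_1=\nu$, $\lambda([X_1,X_2])=1$ and $\lambda([X_1,X_j])=0$ for $j>2$. Denoting by $x^{(2)}$ the component of $x$ in $\fg_2$, set
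\[
t=x_1,\qquad z=\lambda(x^{(2)})+\tfrac12x_1x_2 .
\]
By the Campbell--Hausdorff formula, $X_2z=t$ and $X_jz=0$ for $j\ne2$. So $u=w(t,z)$ solves (\ref{AC}) if and only if
\begin{equation}\label{grushin}
w_{tt}+t^2w_{zz}=W'(w).
\end{equation}
Theorem \ref{known} (i) and (iv) apply to (\ref{grushin}) through this correspondence. In particular, if $|w|\le1$, all derivatives of $w$ are bounded at distance $1$ from the boundary of a strip $\{|t|<T\}$, uniformly in $T$. Solutions satisfy the conservation law
\begin{equation}\label{cons}
\partial_t(w_tw_z)=\partial_z\big(\tfrac12w_t^2+W(w)-\tfrac12t^2w_z^2\big),
\end{equation}
a Hamiltonian identity in the sense of \cite{Gui}. We use it to prescribe the shape of the zero set at infinity. We also need a Liouville theorem in the plane.

\begin{theorem}[see \cite{GG}, \cite{AmC}]\label{plane}
Let $v$ be a bounded solution of $v_{xx}+v_{yy}=W'(v)$ in $\R^2$ whose linearized equation has a positive solution $\phi$. Then $v_x$ and $v_y$ are constant multiples of $\phi$. Consequently either $v\equiv\pm1$, or $v=g(a_1x+b_1y+c_1)$ with $a_1^2+b_1^2=1$.
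\end{theorem}

\begin{theorem}\label{example}
Let $a,b>0$ with $a^2+b^2=1$. Equation (\ref{grushin}) has a smooth solution in $\R^2$ with $w_z>0$ and $\lim_{z\to\pm\infty}w=\pm1$, whose zero set is a graph $z=f(t)$ with
\[
f(t)=-\Big(\frac a{2b}+o(1)\Big)t|t|\qquad\text{as }|t|\to\infty .
\]
\end{theorem}

\begin{proof}
\emph{Step 1: solutions in a strip.} For $T\ge2$ let
\[
\mathcal F(w)=\int_{(-T,T)\times\R}\tfrac12\big(w_t-a(1-w^2)\big)^2+\tfrac12t^2w_z^2+b^2W(w)\,dt\,dz .
\]
The integrand equals $\frac12w_t^2+\frac12t^2w_z^2+W(w)-a\,\partial_t\Phi(w)$. So the Euler--Lagrange equation is (\ref{grushin}), with the natural boundary condition
\begin{equation}\label{neumann}
w_t=a(1-w^2)\quad\text{on }t=\pm T .
\end{equation}
Minimize $\mathcal F$ among the functions with $|w|\le1$ and $w=\pm1$ for $\pm z\ge Z$. Bounded energy gives an $H^1$ bound away from $t=0$, so minimizers exist and form a compact set in $L^1_{loc}$. Let $w^Z$ be one with the least integral over $\{|z|<Z\}$.

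For $\tau>0$, the minimum of $w^Z$ and $w^Z(t,z+\tau)$ is admissible, and their maximum is a translate of an admissible function. The two energies add up to $2\mathcal F(w^Z)$, so the minimum is a minimizer and must coincide with $w^Z$. Thus $w^Z$ is nondecreasing in $z$.

The functions $z\mapsto\int t^2w^Z(t,z)\,dt$ have derivatives bounded in $L^2$, uniformly for $Z\ge1$. Translate $w^Z$ in $z$ so that this function vanishes at $0$. Along a sequence $Z\to\infty$, $w^Z$ converges a.e.\ to a function $w^T$ which is nondecreasing in $z$, has finite energy and satisfies the same normalization.

Let $\phi\in C_0^\infty(\R^2)$. Truncation at $\pm1$ does not increase $\mathcal F$, so $\mathcal F(w^Z+\phi)\ge\lim_{Z'\to\infty}\mathcal F(w^{Z'})$. In $\mathcal F(w^Z+\phi)-\mathcal F(w^Z)$ the terms quadratic in the derivatives of $w^Z$ cancel. We can therefore pass to the limit and obtain $\mathcal F(w^T+\phi)\ge\mathcal F(w^T)$. Hence $w^T$ solves (\ref{grushin}), (\ref{neumann}). The equation is uniformly elliptic near $t=\pm T$, so $w^T$ is smooth up to the boundary, with derivatives bounded uniformly in $z$.

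As $z\to\pm\infty$, $w^T$ converges in $C^1([-T,T])$. The limits are constants in $\{-1,1\}$ because the energy is finite, and they are $\pm1$ respectively by the normalization. By Theorem \ref{known} (iv), $w^T_z>0$ for $|t|<T$, so the zero set is a graph $z=f_T(t)$. Finally, (\ref{cons}) and (\ref{neumann}) give
\begin{equation}\label{momentum}
\int_\R w^T_tw^T_z\,dz=\tfrac43a\qquad(|t|\le T).
\end{equation}

\emph{Step 2: behavior far from the axis.} We claim that, as $\min\{|t|,T-|t|\}\to\infty$,
\begin{equation}\label{far}
w^T(t+x,f_T(t)+|t|y)\to g(ax+by)\quad\text{in }C^1_{loc}(\R^2).
\end{equation}
Consider a sequence $(T_k,t_k)$ of this kind, write $w=w^{T_k}$, and let $a'=(1+a)/2$. We have $|w_t|\le c$ on the line $t=t_k$. By (\ref{momentum}), for a small $\kappa>0$ independent of $k$,
\[
\Big|\int_{\{|w|<1-\kappa\}}w_tw_z\,dz\Big|\le\tfrac43a+2c\kappa\le a'\int_{\{|w|<1-\kappa\}}(1-w^2)w_z\,dz
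\]
on this line. So at some point $(t_k,z_k)$ we have $|w|\le1-\kappa$ and $|w_t|\le a'(1-w^2)$.

The functions $v_k(x,y)=w(t_k+x,z_k+|t_k|y)$ solve $v_{xx}+(1+x/t_k)^2v_{yy}=W'(v)$. A subsequence converges in $C^2_{loc}$ to a solution $v$ of the Euclidean equation. By Harnack's inequality, $\partial_yv_k/\partial_yv_k(0,0)$ subconverges to a positive solution of the linearized equation. Theorem \ref{plane} gives $v=g(a_1x+b_1y+c_1)$. By the choice of $z_k$ we have $|a_1|\le a'<1$, hence $b_1>0$.

The integral (\ref{momentum}) equals $\int\partial_xv_k\,\partial_yv_k(0,y)\,dy$. The part $|y|>Y$ contributes at most $c(2-v_k(0,Y)+v_k(0,-Y))$, which is small for large $Y$ and $k$. So the integral passes to the limit, and $\frac43a_1=\frac43a$. Recentering at the zero of $v_k(0,\cdot)$, we obtain (\ref{far}). In particular, in the same limit,
\begin{equation}\label{slope}
f_T'(t)=-w^T_t/w^T_z=-(a/b+o(1))|t| .
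\end{equation}

\emph{Step 3: passage to the limit.} Fix $t_0$ so that $|f_T'(t)|\le2(a/b)|t|$ for $t_0\le|t|\le T-t_0$, and translate $w^T$ so that $f_T(t_0)=0$. Along a sequence $T\to\infty$, $w^T$ converges in $C^\infty_{loc}$ to an entire solution $w$, and $f_T\to f$ locally uniformly on $[t_0,\infty)$. Then (\ref{far}) holds for $w$ and $f$ as $t\to+\infty$. Hence $w_z>0$ and, as in Step 2,
\[
H(t):=\int_\R w_tw_z\,dz\to\tfrac43a\qquad(t\to+\infty).
\]
The limits $w^\pm(t)=\lim_{z\to\pm\infty}w$ solve $v''=W'(v)$ and tend to $\pm1$ as $t\to+\infty$. So $w^+$ is $1$ or a translate of $g$, and $w^-$ is $-1$ or a translate of $-g$. They cannot both be nonconstant, since $w^-\le w^+$.

Suppose that exactly one of them is nonconstant. Then $w^+-w^-\to0$ as $t\to-\infty$, whence $H(-\infty)=0$. By (\ref{cons}),
\[
H'=\tfrac12(w^+_t)^2+W(w^+)-\tfrac12(w^-_t)^2-W(w^-),
\]
so $H(+\infty)=\pm\int_\R\rho=\pm\frac43$. This is impossible, because $0<a<1$.

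Therefore $w^\pm\equiv\pm1$. The zero set of $w$ is then a graph $z=f(t)$ over all of $\R$, and $f_T\to f$ in $C^1_{loc}(\R)$. It remains to integrate (\ref{slope}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Let $u=w(t,z)$, with $w$ as in Theorem \ref{example}. By Lemma \ref{field}, applied to $w(t,z+\tau)$, $u$ is a minimizer in $\G$. It is not one-dimensional, since it depends on $x^{(2)}$.

In $B_R$ we have $|z|\le C_1R^2$, with $C_1$ independent of $a$ and $b$. Given $\sigma>0$, choose $b$ so small that $a\sigma^2>4bC_1$. For large $R$ we then have $f(t)<-C_1R^2$ if $t>\sigma R$, and $f(t)>C_1R^2$ if $t<-\sigma R$. So $u$ has the sign of $t_\nu$ in $B_R\cap\{|t_\nu|>\sigma R\}$. By Remark \ref{sign}, $\limsup_{R\to\infty}\mathcal E(u,\nu,R)\le c\sigma$, and $\sigma$ is arbitrary.
\end{proof}

\end{document}
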